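\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{palatino}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A characterization of circular steady Euler flows]{A necessary and sufficient condition for the circular symmetry of steady solutions of the 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Euler equations; circular flows; rotating vortices; free boundary problems; continuous Steiner symmetrization.}
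\subjclass[2020]{35B06; 35N25; 35Q31; 76B03; 76B47.}

\begin{abstract}
Let $u$ be a compactly supported steady solution of the 2D Euler equations, and let $\Omega$ be a connected component of $\{u\neq 0\}$. We prove that $\Omega$ is an annulus with concentric circular streamlines if and only if all the closed streamlines in $\Omega$ turn in the same direction. Nothing is assumed on the stagnation set or on the sign of the vorticity. The same criterion holds for flows with bounded vorticity and finite energy, for stationary and uniformly rotating solutions in the Yudovich class, for flows in a disk, and for free boundary problems with any number of holes.

The proof does not pass through a semilinear elliptic equation. It rests on a monotonicity formula for nested streamlines, which involves the midpoints of their chords.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the symmetry of steady ideal flows in the plane, that is, of solutions to
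\begin{equation}\label{euler}
u\cdot\nabla u=-\nabla p,\qquad \dv u=0 .
\end{equation}
In terms of the stream function $\phi$, the vorticity $\omega$ and the Bernoulli function $B$, given by $u=\nabla^\perp\phi$, $\omega=\Delta\phi$ and $B=p+\frac12|u|^2$, these equations read
\begin{equation}\label{bern}
\nabla B=\omega\,\nabla\phi .
\end{equation}

Every radial $\phi$ gives a solution, and so does every sum of radial functions with disjoint supports. Ruiz \cite{ruiz} asked whether there are compactly supported solutions with noncircular streamlines. He showed that there are none, under mild regularity assumptions, if $\{u\ne0\}$ is an annular domain. Such solutions do exist, however. Lipschitz examples were found in \cite{gps,efrs}, examples of class $C^k$ in \cite{efr}, and $C^\infty$ examples very recently in \cite{ef}. It remains to understand what separates the circular flows from the others, and this is the question that we answer here.

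The known sufficient conditions for circular symmetry are mainly of two kinds. Those of the first kind restrict the stagnation set or the topology of the streamlines. Hamel and Nadirashvili \cite{hn} and Wang and Zhan \cite{wz} consider annuli without stagnation points, disks with a single one, and related free boundary problems. Drivas and Nualart \cite{dn} consider laminar flows. De Regibus, Esposito and Ruiz \cite{der} consider finite energy flows with connected stagnation set whose vorticity has no local extrema near infinity.

The conditions of the second kind restrict the sign of the vorticity. G\'omez-Serrano, Park, Shi and Yao \cite{gpsy} proved that a smooth, nonnegative, compactly supported stationary vorticity is radial, and they obtained similar results for rotating solutions. These have been extended to the disk in \cite{fwz} and to vorticities in $C^1\cap L^1\cap L^\infty$ in \cite{fwxz}. Such theorems say nothing about compactly supported velocities, whose vorticity has zero mean.

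For shear flows in a strip a necessary and sufficient condition has been given in \cite{gwxy}. We show that there is a simple one for circular flows, and that it lies behind the hypotheses of both kinds.

By a \emph{steady flow} in an open set $\cO\subset\R^2$ we mean a solution of \eqref{euler} with $u,p\in W^{1,q}_{loc}(\cO)$ for some $q>2$. This covers classical solutions as well as vortex patches. A \emph{closed streamline} is a $C^1$ Jordan curve along which $u$ is tangent and nowhere zero. It is oriented by $u$, either clockwise or counterclockwise. We write $K(z)=z^\perp/(2\pi|z|^2)$ for the Biot--Savart kernel.

Our main result is the following.

\begin{thmx}\label{A}
Let $u$ be a steady flow in $\R^2$. Assume that:
\begin{enumerate}
\item[(A1)] $u(z)\to0$ and $p(z)\to0$ as $|z|\to\infty$.
\item[(A2)] Either $u\in L^2(\R^2)$, or $u=K*\omega$ with $\omega\in L^1(\R^2)$.
\end{enumerate}
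Let $\Omega$ be a connected component of $\{u\ne0\}$. Then the following are equivalent:
\begin{enumerate}
\item[(i)] All the closed streamlines contained in $\Omega$ have the same orientation.
\item[(ii)] There exist $z_0\in\R^2$, $0\le R_1<R_2\le+\infty$ and a function $V$ such that $\Omega=\{R_1<|z-z_0|<R_2\}$ and
$$u(z)=V(|z-z_0|)\,(z-z_0)^\perp\quad\text{in }\Omega .$$
\end{enumerate}
\end{thmx}

After adding a constant to $p$, both assumptions hold if $u$ has compact support. Moreover, (A1) follows from (A2) whenever $\omega$ is bounded (Remark \ref{yud}).

The stagnation set in Theorem \ref{A} is arbitrary. A priori, $\Omega$ may have a rough boundary, infinitely many holes and any number of saddle points, and $\omega$ may change sign. The theorem says that symmetry can only be broken by eddies that turn in opposite directions and are not separated by a curve or region of stagnation points.

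The criterion is also valid in bounded domains, for circular walls and for free boundaries.

\begin{thmx}\label{B}
Let $\cO$ be a bounded $C^1$ domain, with outer boundary $\Gamma_0$ and inner boundary components $\Gamma_1,\dots,\Gamma_n$, $n\ge0$. Let $u\in W^{1,q}(\cO)$ be a steady flow with $u\cdot\nu=0$ on $\partial\cO$. Assume that:
\begin{enumerate}
\item[(B1)] Either $|u|$ is constant on $\Gamma_0$, or $\Gamma_0$ is a circle centered at the origin.
\item[(B2)] For each $i\ge1$, either $|u|$ is constant on $\Gamma_i$, or $\Gamma_i$ is a circle centered at the origin on which $u$ does not vanish.
\end{enumerate}
Then {\rm(i)} and {\rm(ii)} are equivalent for every connected component $\Omega$ of $\{z\in\cO:\ u(z)\neq0\}$.
\end{thmx}

The constants may depend on $i$ and may be zero. In particular, Theorem \ref{B} applies to every steady flow in a disk that is tangent to the boundary.

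Next we consider vorticities that rotate rigidly with angular velocity $\alpha$. In the rotating frame the velocity is $u=K*\omega_0-\alpha z^\perp$, and the equation is $\dv(\omega_0u)=0$. Hence $u$ is a steady flow, with vorticity $\omega=\omega_0-2\alpha$.

\begin{thmx}\label{C}
Let $\omega_0\in L^1(\R^2)\cap L^\infty(\R^2)$ and $\alpha\in\R$. Assume that $u=K*\omega_0-\alpha z^\perp$ satisfies $\dv(\omega_0u)=0$. Then {\rm(i)} and {\rm(ii)} are equivalent for every connected component $\Omega$ of $\{u\ne0\}$.
\end{thmx}

There is no restriction on $\alpha$. The relation with the earlier results is displayed by the following consequences.

\begin{corx}\label{D}
Let $u$ be as in Theorem \ref{A}, \ref{B} or \ref{C}.
\begin{enumerate}
\item If $\R^2\setminus\Omega$ has at most one bounded component, then {\rm(ii)} holds.
\item If the fluid fills the plane and $\omega$ does not change sign, then $\phi$ is radial with respect to some point.
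\item Assume that the fluid fills the plane or a disk and that its interior stagnation points are isolated. Then either $\phi$ is radial, or $\phi$ has both an interior local maximum and an interior local minimum.
\end{enumerate}
\end{corx}

Assertion (1) contains Theorems A and D of \cite{ruiz}, and (2) contains the radial symmetry proved in \cite{fwxz}. Assertion (3) allows any number of eddies and imposes no sign on the vorticity. It shows, for instance, that a figure-eight pattern around two eddies of the same orientation is never a steady flow in a disk.

Let us describe the proof. The results of the first kind are obtained by showing that $-\Delta\phi=f(\phi)$ for a single function $f$. This is not available here, since $\omega$ may take different values on different components of a level set of $\phi$. What survives is that $\omega$ is constant on each closed streamline.

If all closed streamlines are clockwise, the superlevel sets of $\phi$ have no holes. Thus the two ends of any horizontal chord of a superlevel set lie on the same streamline, and they carry the same vorticity. We slide each chord with a speed that is a monotone function of its midpoint. By the previous observation the Dirichlet energy is stationary under this variation. On the other hand, we bound its rate of decrease from below by an explicit integral, which vanishes only if $\nabla\phi$ takes mirror values at the ends of each chord. When the variation is localized between streamlines, this gives a monotonicity formula (Proposition \ref{mono}). The three theorems follow from it by estimating the boundary terms.

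Several ideas here come from earlier work. The variation is an infinitesimal form of the continuous Steiner symmetrization of Brock \cite{brock1,brock2}, and the mirror condition is his notion of local symmetry. Brock's method was applied to steady flows in \cite{ruiz,wz,der,fwz} and to overdetermined problems in \cite{brock3,cwz}. The absence of holes, deduced there from the sign of the vorticity, is used in \cite{fwz,fwxz}. The monotonicity of the interaction between two intervals appears in \cite{chvy}, and approximating the Dirichlet energy by means of the heat kernel goes back to \cite{lieb}. The new points are the criterion itself, its validity on each component separately, and the monotonicity formula. Apart from textbook material, we only use the Sard theorem in Sobolev spaces \cite{depascale}.

Section 2 collects some facts on streamlines and their chords. Section 3 proves the basic inequality, which holds for arbitrary functions. In Section 4 we derive the monotonicity formula and settle the case of compact support. Theorem \ref{A} is proved in Section 5, and Theorems \ref{B} and \ref{C} in Section 6. Section 7 contains the proof of Corollary \ref{D}, some examples and an open question.

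\medskip

{\bf Notation:} We write $z=(x,y)$, $z^\perp=(-y,x)$, $e_r=z/|z|$ and $A_R=\{R<|z|<2R\}$. The reflection $(\xi_1,\xi_2)\mapsto(-\xi_1,\xi_2)$ is denoted by $\cR$. On a Jordan curve, $\nu=(\nu_1,\nu_2)$ is the outer unit normal.

It is obvious that (ii) implies (i). Since $-u$ is a steady flow whenever $u$ is, we will prove (ii) assuming that the closed streamlines in $\Omega$ are clockwise.

\section{Closed streamlines and their chords}

Let $v\in W^{1,q}_{loc}(\cO)$ be divergence free. Locally $v=\nabla^\perp\phi$ with $\phi\in W^{2,q}_{loc}\subset C^1$, and the field $\nabla\phi=-v^\perp$ is defined in all of $\cO$. By \cite{depascale}, \emph{the set of critical values of a function in $W^{2,q}_{loc}$, $q>2$, defined in a planar open set, has measure zero}.

Near a closed streamline the function $\phi$ is single valued. By the implicit function theorem, the streamline has arbitrarily small neighborhoods $N$ with $C^1$ coordinates $(s,\phi)\in\mathbb S^1\times(c-\delta,c+\delta)$. We call such a set $N$, with compact closure in $\{v\ne0\}$, a \emph{collar}. The streamlines in $N$ are closed, and they are clockwise exactly when $\phi$ increases towards their interior. If $v$ solves \eqref{euler} in $N$, then \eqref{bern} gives $\partial_sB=0$. Hence there is $g\in W^{1,q}$ such that
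\begin{equation}\label{local}
B=g(\phi),\qquad \omega=g'(\phi)\quad\text{a.e. in }N .
\end{equation}

We say that $v\in W^{1,q}_{loc}(\cO)$ is a \emph{clockwise field} if it is divergence free, it solves \eqref{euler} in the open set $\{v\ne0\}$, and all its closed streamlines are clockwise. The next lemma isolates one component of the flow.

\begin{lemma}\label{cut}
Let $u$ be a steady flow in $\cO$, and let $\Omega$ be a component of $\{u\ne0\}$ whose closed streamlines are all clockwise. Then $v=u1_\Omega$ is a clockwise field, and $\nabla v=1_\Omega\nabla u$.
\end{lemma}

\begin{proof}
The field $v_\e=(1-\e/|u|)^+\,u1_\Omega$ vanishes near $\partial\Omega\cap\cO$, so it belongs to $W^{1,q}_{loc}(\cO)$. Moreover $|\nabla v_\e|\le C|\nabla u|$. As $\e\to0$ we have $v_\e\to v$ uniformly and $\nabla v_\e\to1_\Omega\nabla u$ a.e. This gives the formula for $\nabla v$, and the rest follows.
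\end{proof}

The orientation of the streamlines enters through the following lemma. We say that $c$ is a regular value of a continuous function $\phi$ if $\phi$ is $C^1$, with nonzero gradient, near every point of $\{\phi=c\}$.

\begin{lemma}\label{holes}
Let $\phi\in C(\R^2)$. Assume that almost every value of $\phi$ is regular, and that $\phi$ increases towards the interior across every closed level curve at a regular value. Then:
\begin{enumerate}
\item $\min_{|z|\le R}\phi=\min_{|z|=R}\phi$ for all $R>0$.
\item If $c$ is regular, each bounded component of $\{\phi>c\}$ is the interior of a closed level curve.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, take a regular value $c$ between the two minima. Then $\{\phi<c\}$ has a bounded component, which is a $C^1$ domain. Across its outer boundary $\phi$ decreases towards the interior, a contradiction. In (2) the component is bounded by finitely many closed level curves, and an inner one would give the same contradiction.
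\end{proof}

Let $\gamma$ be a $C^1$ Jordan curve. A \emph{chord} of $\gamma$ is a segment that joins two points of $\gamma$, lies otherwise in the interior of $\gamma$, and is transversal to $\gamma$ at both ends. Chords persist under small changes of one end and of the direction, and under $C^1$ small changes of $\gamma$.

If $z\in\gamma$ is an end of a horizontal chord $[a,b]\times\{y\}$, we denote the other end by $z^*$ and we put
$$m=m(z)=\frac{a+b}2 .$$
By the Sard theorem in dimension one, almost every horizontal line is transversal to $\gamma$. Thus $m$ is defined at almost every point of $\gamma$ where $\nu_1\ne0$, and for bounded $F$,
\begin{equation}\label{slice}
\int_\gamma F\,\nu_1\,ds=\int_\R\ \sum_{\text{chords at height }y}\big[F(b,y)-F(a,y)\big]\,dy .
\end{equation}

\begin{lemma}\label{circle}
Assume that, for every chord of $\gamma$, the outer normals at the two ends are mirror images with respect to the perpendicular bisector of the chord. Then $\gamma$ is a circle.
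\end{lemma}

\begin{proof}
Choose coordinates so that $0\in\gamma$ and $\nu(0)=(0,-1)$. For $\theta\in(0,\pi)$ put $e_\theta=(\cos\theta,\sin\theta)$, and let $\rho(\theta)e_\theta$ be the first point after $0$ at which the ray of direction $e_\theta$ meets $\gamma$. The function $\rho$ is positive and lower semicontinuous. Let $T$ be the set of angles for which this intersection is transversal. By the Sard theorem, applied to the polar angle on $\gamma\cap\{y>0\}$, the set $T$ is dense. By hypothesis, for $\theta\in T$,
\begin{equation}\label{angles}
\nu\cdot e_\theta=\sin\theta,\qquad \nu\cdot e_\theta^\perp=-\cos\theta\qquad\text{at }\rho(\theta)e_\theta .
\end{equation}

Given any $\theta\in(0,\pi)$, the point $\rho(\theta)e_\theta$ is a limit of exterior points whose polar angles $\theta_j$ belong to $T$. Then $\limsup\rho(\theta_j)\le\rho(\theta)$, and so $\rho(\theta_j)\to\rho(\theta)$ by semicontinuity. Therefore \eqref{angles} holds at $\theta$, and $T=(0,\pi)$.

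It follows that $\rho$ is $C^1$, and \eqref{angles} gives $\rho'\sin\theta=\rho\cos\theta$. Hence $\rho$ is a multiple of $\sin\theta$. Thus the Jordan curve $\gamma$ contains a circle, and must coincide with it.
\end{proof}

\section{An inequality for the chords of a function}

From now on we fix $\ell>0$ and a smooth odd function $\psi$ such that
$$\psi'>0\ \text{ in }(-\ell,\ell),\qquad \psi=1\ \text{ in }[\ell,+\infty).$$
We also take a smooth function $\beta:\R\to[0,1]$ with $\beta=1$ in $[-\ell,\ell]$, and we put $\chi=\chi(y)=\beta(y)^2$. We will use $\chi\equiv1$ except in Section 5.

In this section $\phi\in C^1_c(\R^2)$ is an arbitrary nonnegative function with $\Delta\phi\in L^1(\R^2)$. A pair $(y,c)\in\R\times(0,\infty)$ is \emph{good} if $c$ is a regular value of $\phi(\cdot,y)$. Good pairs form an open set, which has full measure by the Sard theorem in dimension one. For a good pair, $\{x:\ \phi(x,y)>c\}$ is a finite union of intervals $(a,b)$, with $\phi_x(a,y)>0>\phi_x(b,y)$.

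Let $\cC$ be the set of all such quadruples $I=(y,c,a,b)$, which we call the chords of $\phi$. Locally $a$ and $b$ are $C^1$ functions of $(y,c)$, and we give $\cC$ the measure $d\mu=dy\,dc$. The change of variables $c=\phi(x,y)$ and the layer cake formula yield
\begin{equation}\label{area}
\int_{\{\phi_x>0\}}F\phi_x=\int_\cC F(a,y)\,d\mu,\qquad \int_{\{\phi_x<0\}}F|\phi_x|=\int_\cC F(b,y)\,d\mu,
\end{equation}
\begin{equation}\label{cake}
\int_{\R^2}F\phi=\int_\cC\int_a^bF(x,y)\,dx\,d\mu .
\end{equation}
In particular $\mu$ is finite. Almost every $z\in\{\phi_x\ne0\}$ is an end of exactly one chord, and we define $z^*$ and $m(z)$ as before. Integrands involving $m$ or $z^*$ are taken to be zero where these are not defined. By \eqref{area}, for $F\in L^1_{loc}$,
\begin{equation}\label{balance}
\int_{\R^2}F\,\psi(m)\,\phi_x=\int_\cC\psi(m)\big[F(a,y)-F(b,y)\big]\,d\mu .
\end{equation}

\begin{proposition}\label{ineq}
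For every $\phi$ as above,
$$\frac14\int_{\R^2}\chi\,\psi'(m)\,\big|\nabla\phi(z^*)-\cR\nabla\phi(z)\big|^2\,dz\ \le\ \int_{\R^2}\psi(m)\,\phi_x\,\big(\chi\,\Delta\phi+\chi'\phi_y\big)\,dz .$$
\end{proposition}

\begin{proof}
Put $w=\beta\psi(m)\phi_x\in L^\infty$ and $f=\beta\phi$. Since $\phi$ takes the same value at both ends of a chord, \eqref{balance} gives $\int wf=0$ and $\int w\beta''\phi=0$. As $\Delta f=\beta\Delta\phi+2\beta'\phi_y+\beta''\phi$, the right hand side of the inequality equals $\int w\Delta f$. Moreover $(e^{t\Delta}f-f)/t\to\Delta f$ in $L^1$ as $t\to0$. Hence it suffices to estimate from below
\begin{equation}\label{limit}
\int_{\R^2}w\,\Delta f=\lim_{t\to0^+}\frac1t\int_{\R^2}w\,e^{t\Delta}f .
\end{equation}

\medskip{\bf Step 1.} \emph{The last integral is a double integral over $\cC$ with nonnegative integrand.}

\medskip
Let $G_t(s)=(4\pi t)^{-1/2}e^{-s^2/4t}$ and $\Phi_t(s)=\int_0^sG_t$. In this proof we mark with a tilde the data of a second chord $\tilde I$. By \eqref{cake},
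$$e^{t\Delta}f(x,y)=\int_\cC\beta(\tilde y)\,G_t(y-\tilde y)\big[\Phi_t(\tilde b-x)-\Phi_t(\tilde a-x)\big]\,d\mu(\tilde I).$$
Define
$$k_t(I,\tilde I)=\Phi_t(\tilde a-a)+\Phi_t(\tilde b-b)-\Phi_t(\tilde b-a)-\Phi_t(\tilde a-b).$$
This function is bounded and antisymmetric. Using \eqref{balance} and then exchanging $I$ and $\tilde I$, we get
\begin{align}
\int_{\R^2}w\,e^{t\Delta}f&=-\iint\beta(y)\beta(\tilde y)G_t(y-\tilde y)\,\psi(m)\,k_t\,d\mu\,d\mu\notag\\
&=\frac12\iint\beta(y)\beta(\tilde y)G_t(y-\tilde y)\big[\psi(\tilde m)-\psi(m)\big]k_t\,d\mu\,d\mu .\label{double}
\end{align}
Let $d=\tilde m-m$, and let $l,\tilde l$ be the half lengths of the chords. Then
$$k_t=S(\tilde l-l)-S(\tilde l+l),\qquad\text{where } S(s)=\int_{s-d}^{s+d}G_t .$$
If $d>0$, the function $S$ is even and decreasing for $s>0$, so that $k_t>0$. Since $S$ is odd with respect to $d$, the kernel $k_t$ always has the sign of $\tilde m-m$. As $\psi$ is nondecreasing, the integrand in \eqref{double} is nonnegative.

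\medskip{\bf Step 2.} \emph{The contribution of nearby chords.}

\medskip
Fix $I\in\cC$ and write
$$\nabla\phi(a,y)=(s_1,\sigma_1),\qquad\nabla\phi(b,y)=(-s_2,\sigma_2),\qquad s_1,s_2>0 .$$
Given $(\xi,\kappa)\in\R^2$ and $t$ small, let $\tilde I$ be the chord close to $I$ with $\tilde y=y+\sqrt t\,\xi$ and $\tilde c=c+\sqrt t\,\kappa$. Put $X_i=(\kappa-\sigma_i\xi)/s_i$. As $t\to0$ we have $(\tilde a-a)/\sqrt t\to X_1$ and $(\tilde b-b)/\sqrt t\to-X_2$. Therefore
$$k_t\to\Phi_1(X_1)-\Phi_1(X_2),\qquad\frac{\psi(\tilde m)-\psi(m)}{\sqrt t}\to\psi'(m)\,\frac{X_1-X_2}2 .$$
Also, $G_t(y-\tilde y)\,d\tilde y\,d\tilde c=\sqrt t\,G_1(\xi)\,d\xi\,d\kappa$. By Step 1 we may discard all the other chords and apply Fatou's lemma, first in $(\xi,\kappa)$ and then in $I$. From \eqref{limit} and \eqref{double} we obtain
\begin{equation}\label{fatou}
\int_{\R^2}w\,\Delta f\ \ge\ \frac14\int_\cC\chi\,\psi'(m)\,\Lambda(I)\,d\mu,
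\end{equation}
where
$$\Lambda(I)=\iint_{\R^2}G_1(\xi)\,(X_1-X_2)\big(\Phi_1(X_1)-\Phi_1(X_2)\big)\,d\kappa\,d\xi .$$

\medskip{\bf Step 3.} \emph{Computation of $\Lambda$.}

\medskip
With $\kappa_i=\sigma_i\xi+s_i\zeta$ we can write
$$\Phi_1(X_1)-\Phi_1(X_2)=\int_\R G_1(\zeta)\big[1_{\{\kappa>\kappa_1\}}-1_{\{\kappa>\kappa_2\}}\big]\,d\zeta .$$
The function $X_1-X_2$ is affine in $\kappa$. It equals $(\kappa_2-\kappa_1)/s_2$ at $\kappa_1$, and $(\kappa_2-\kappa_1)/s_1$ at $\kappa_2$. Since $G_1$ has variance $2$,
\begin{align*}
\Lambda(I)&=\frac12\Big(\frac1{s_1}+\frac1{s_2}\Big)\iint_{\R^2}G_1(\xi)G_1(\zeta)\,(\kappa_2-\kappa_1)^2\,d\xi\,d\zeta\\
&=\Big(\frac1{s_1}+\frac1{s_2}\Big)\big[(s_1-s_2)^2+(\sigma_1-\sigma_2)^2\big].
\end{align*}
The bracket is the value of $|\nabla\phi(z^*)-\cR\nabla\phi(z)|^2$ at either end of $I$. By \eqref{area}, $d\mu/s_1$ and $d\mu/s_2$ correspond to the Lebesgue measure at the left and at the right ends, respectively. Thus \eqref{fatou} is the desired inequality.
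\end{proof}

\section{A monotonicity formula. The case of compact support}

Let $v=\nabla^\perp\phi$ be a clockwise field in $\cO$. If $z$ lies on a closed streamline, then $z^*$ and $m(z)$ now refer to the horizontal chords of that streamline. They are defined and continuous on an open set. For a closed streamline $\gamma$ and a set $E\subset\cO$ we define
\begin{align*}
Q(\gamma)&=-\frac12\int_\gamma\chi\,\psi(m)\,|v|^2\,\nu_1\,ds,\\
\cD(E)&=\frac14\int_E\chi\,\psi'(m)\,\big|\nabla\phi(z^*)-\cR\nabla\phi(z)\big|^2\,dz .
\end{align*}

We observe that $Q$ is continuous along the streamlines of a collar. Indeed, in the coordinates $(s,\phi)$ the integrand is bounded. It is continuous with respect to $\phi$ at the points of $\gamma$ where $\nu_1=0$ and at the ends of horizontal chords, hence for almost every $s$.

\begin{proposition}\label{mono}
Let $v$ be a clockwise field in $\cO$. Let $G$ be a bounded domain with $\overline G\subset\cO$, whose boundary consists of disjoint closed streamlines $\gamma_0,\gamma_1,\dots,\gamma_n$, the outer one being $\gamma_0$. Then
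\begin{equation}\label{formula}
\cD(G)\ \le\ Q(\gamma_0)-\sum_{i=1}^nQ(\gamma_i)+\int_G|\chi'|\,|v|^2 .
\end{equation}
Moreover, if $\cO=\R^2$, $v$ has compact support and $\chi\equiv1$, then $\cD(\R^2)=0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} \emph{Truncation.}

\medskip
Let $H:[0,1]\to[0,1]$ be smooth and nondecreasing, with $H=0$ near $0$ and $H=1$ near $1$. Let $c_i$ be the value on $\gamma_i$ of a local stream function $\phi$. For small $\delta$, let $N_i$ be the part of the collar $\{|\phi-c_i|<\delta\}$ of $\gamma_i$ that lies in $G$. Define $h=H(|\phi-c_i|/\delta)$ in $N_i$, $h=1$ in the rest of $G$, and $h=0$ outside $G$.

Then $h\in C^1_c(G)$ is constant on streamlines, and $h\nabla\phi$ is curl free in $\R^2$. Hence $h\nabla\phi=\nabla\hat\phi$ for some $\hat\phi\in W^{2,q}(\R^2)$ with compact support.

The closed streamlines of $hv$ are closed streamlines of $v$, so Lemma \ref{holes} applies to $\hat\phi$. It gives $\hat\phi\ge0$. It also shows that, for almost every $c>0$, each component of $\{\hat\phi>c\}$ is the interior of a closed streamline of $v$. Therefore \emph{almost every chord of $\hat\phi$ is a chord of a closed streamline of $v$}, and the two definitions of $z^*$ agree a.e. in $\{\hat\phi_x\ne0\}$. Since $h(z^*)=h(z)$, Proposition \ref{ineq} yields
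\begin{equation}\label{trunc}
\frac14\int_Gh^2\chi\,\psi'(m)\big|\nabla\phi(z^*)-\cR\nabla\phi(z)\big|^2\le\int_G\chi\,\psi(m)\,\hat\phi_x\,\Delta\hat\phi+\int_G|\chi'|\,|v|^2 .
\end{equation}
We will use the decomposition $\Delta\hat\phi=h\omega+\nabla h\cdot\nabla\phi$, where $\omega=\Delta\phi$.

\medskip{\bf Step 2.} \emph{The vorticity does not contribute.}

\medskip
The closed streamlines are covered by countably many collars, and \eqref{local} holds in each of them. By \eqref{area}, the chords having an end in a given null set form a $\mu$-null set. Thus $\chi h\omega$ takes the same value at the two ends of almost every chord of $\hat\phi$. By \eqref{balance},
$$\int_G\chi\,\psi(m)\,\hat\phi_x\,h\,\omega=0 .$$

\medskip{\bf Step 3.} \emph{Conclusion.}

\medskip
Since the streamlines are clockwise, we have $\phi>c_0$ in $N_0$ and $\phi<c_i$ in $N_i$ for $i\ge1$. Also, $\phi_x=-|v|\nu_1$ on each of them. By the coarea formula,
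$$\int_{N_i}\chi\,\psi(m)\,h\,\phi_x\,\nabla h\cdot\nabla\phi=\pm\int_0^1(H^2)'(\tau)\;Q\big(\{\phi=c_i\pm\delta\tau\}\big)\,d\tau,$$
with the upper sign for $i=0$ and the lower sign otherwise. This tends to $\pm Q(\gamma_i)$ as $\delta\to0$. Passing to the limit in \eqref{trunc} by Fatou's lemma, we obtain \eqref{formula}.

If $v$ has compact support in $\R^2$, then Steps 1 and 2 apply with $G=\R^2$ and $h\equiv1$, and they give the last assertion.
\end{proof}

If a collar $N$ is contained in the disk $\{|z|<\ell\}$, then $\chi=1$ and $\psi'(m)>0$ in the integral that defines $\cD(N)$. We will always take $\ell$ so large. Then $\cD(N)$ does not depend on $\chi$, but it does depend on which direction is chosen as the horizontal one.

\begin{lemma}\label{end}
Let $v$ be a clockwise field, either in $\cO=\R^2$ or in a bounded $C^1$ domain $\cO$. In the second case assume that $v\in C(\overline\cO)$ and $v\cdot\nu=0$ on $\partial\cO$. Suppose that $\Omega=\{v\neq0\}$ is connected and contains a closed streamline. Suppose also that, for every collar $N$, we have $\cD(N)=0$ for almost every rotation of the axes about the origin. Then $v$ satisfies {\rm(ii)}.
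\end{lemma}

\begin{proof}
Let $N$ be a collar. By hypothesis, and by the persistence of chords, the values of $\nabla\phi$ at the two ends of \emph{every} chord of a streamline in $N$ are mirror images. By Lemma \ref{circle} these streamlines are circles. Any two points of a circle are the ends of a chord, so $|v|$ is constant on each of them.

These circles are concentric. Indeed, $|\nabla\phi|$ is a positive continuous function of $\phi$ in $N$, so a suitable function $F(\phi)\in C^1(N)$ satisfies $|\nabla F(\phi)|=1$. Take two of the circles, and let $d>0$ be the difference of the values of $F(\phi)$ on them. Every path that joins them has length at least $d$. From each point of the outer circle, an integral curve of $\nabla\phi$ reaches the inner one after length $d$. Thus all the points of the outer circle are at distance $d$ from the inner one, and the centers coincide.

Let $z_0$ be the center given by one collar. Let $\Omega'$ be the union of the circles centered at $z_0$ that are closed streamlines with constant speed. We have shown that $\Omega'$ is nonempty and open.

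Let $z\in\Omega$ be a limit of points of $\Omega'$. By continuity $z\ne z_0$, and $v$ is tangent, with constant nonzero speed, to the circle $C\subset\overline\cO$ through $z$ with center $z_0$. Near a point of $C\cap\partial\cO$, the level set of $\phi$ through that point is an arc of $\partial\cO$. Hence $C\cap\partial\cO$ is open and closed in $C$. It does not contain $z$, so it is empty, and $z\in\Omega'$. Since $\Omega$ is connected we get $\Omega'=\Omega$, which is (ii).
\end{proof}

We can now treat the bounded components of any flow in the plane. In particular, this proves Theorem \ref{A} for compactly supported flows.

\begin{proposition}\label{compact}
Let $u$ be a steady flow in $\R^2$, and let $\Omega$ be a bounded component of $\{u\ne0\}$. Then {\rm(i)} implies {\rm(ii)}.
\end{proposition}

\begin{proof}
By Lemma \ref{cut}, $v=u1_\Omega$ is a clockwise field with compact support. A regular level curve of its stream function is a closed streamline in $\Omega$. Now apply the last assertion of Proposition \ref{mono} in every direction, and then Lemma \ref{end}.
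\end{proof}

\section{Proof of Theorem \ref{A}}

We begin with the information that (A2) gives at infinity.

\begin{lemma}\label{far}
Let $U$ be a vector field that belongs to $L^2(\R^2)$, or that has the form $K*\omega$ with $\omega\in L^1(\R^2)$. Then
$$\sup_{R>0}\frac1R\int_{A_R}|U|<\infty,\qquad\lim_{R\to\infty}\frac1R\int_{A_R}|U\cdot e_r|=0 .$$
\end{lemma}

\begin{proof}
In the first case both claims follow from the Cauchy--Schwarz inequality. In the second case, $\int_{|z|<2R}|K(z-z')|\,dz\le2R$ for all $z'$, so the supremum is at most $2\|\omega\|_{L^1}$. By this bound and density, it suffices to prove the limit when $\omega$ has compact support. In that case $U\cdot e_r=O(|z|^{-2})$.
\end{proof}

\begin{remark}\label{yud}
If $\omega$ is bounded, then {\rm(A2)} implies {\rm(A1)}. Indeed, $u$ belongs to $L^2$ or to $L^3$, so interior estimates bound $u$ in $W^{1,4}$ uniformly on unit balls. Hence $u$ is uniformly continuous, tends to zero, and lies in $L^4$. The gradient $\nabla p=-u\cdot\nabla u$ is bounded in $L^4$ uniformly on unit balls, so $p$ is uniformly continuous too. Finally, $\nabla p=-\dv(u\otimes u)$ with $u\otimes u\in L^2$, so $p\in L^2$ after adding a constant. Thus $p\to0$.
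\end{remark}

\begin{proof}[Proof of Theorem \ref{A}]
Let $v=u1_\Omega$, let $\phi$ be the stream function of $v$, and put $L=\inf\phi\in[-\infty,+\infty)$. Notice that $\phi>L$ in $\Omega$.

\medskip{\bf Step 1.} \emph{There are large closed streamlines on which the speed is small.}

\medskip
By Lemma \ref{far} there are radii $\rho_j\to\infty$ with $\int_{|z|=\rho_j}|v\cdot e_r|\,ds\to0$. The oscillation of $\phi$ on these circles tends to zero. By Lemma \ref{holes}, the minimum of $\phi$ on them tends to $L$, and hence so does its maximum. Therefore all the components of $\{\phi>c\}$ are bounded if $c>L$. If $c$ is regular, they are interiors of closed streamlines. In particular, $\Omega$ contains closed streamlines.

Fix a collar $N\subset\Omega$ and regular values $c_j\downarrow L$, with $c_j<\min_{\overline N}\phi$. Let $D_j$ be the component of $\{\phi>c_j\}$ that contains $N$, and let $\gamma_j=\partial D_j$. We claim that
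$$\e_j:=\max_{\gamma_j}|u|\to0 .$$
Indeed, up to a subsequence, points $z_j\in\gamma_j$ either go to infinity or converge to a minimum point of $\phi$. In both cases $u(z_j)=v(z_j)\to0$.

\medskip{\bf Step 2.} \emph{If $\chi$ has compact support, then}
\begin{equation}\label{step2}
\limsup_{j\to\infty}Q(\gamma_j)\le\int_{\R^2}|\chi'|\,|u|^2 .
\end{equation}

Let $M>0$ and $\psi_M(x)=\psi(x-M)$. We split $Q(\gamma_j)=Q_1+Q_2+Q_3$ according to
$$\psi(m)=\big[\psi(m)-\psi(x)\big]+\big[\psi(x)-\psi_M(x)\big]+\psi_M(x).$$
The chords at a given height are disjoint, and $\psi$ is monotone. Slicing as in \eqref{slice}, we get
$$|Q_1|\le\frac{\e_j^2}2\int_\R\chi\sum\big[\psi(b)-\psi(a)\big]\,dy\le\e_j^2\int_\R\chi\,dy\to0 .$$
The function $\zeta=\chi(y)[\psi(x)-\psi_M(x)]$ is nonnegative and has compact support. Since $|v|=-\partial_\nu\phi$ on $\gamma_j$,
$$|Q_2|\le\e_j\int_{\gamma_j}\zeta\,|v|\,ds=-\e_j\int_{D_j}\dv(\zeta\nabla\phi)\le\e_j\,\|\dv(\zeta\nabla\phi)\|_{L^1(\R^2)}\to0 .$$

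For $Q_3$ we use the original flow $u$, which solves \eqref{euler} in all of $D_j$. By \eqref{local}, on $\gamma_j$ we have $-\frac12|u|^2=p-B_j$ for some constant $B_j$. Testing the identity $\dv(u\otimes u+(p-B_j)\mathrm{Id})=0$ in $D_j$ against the field $(\chi\psi_M,0)$, we find
$$Q_3=\int_{D_j}(p+u_1^2-B_j)\,\chi\,\psi_M'+\int_{D_j}u_1u_2\,\chi'\,\psi_M .$$
The second integral is at most $\int|\chi'||u|^2$. If $\bigcup_jD_j$ is bounded, the first one vanishes for large $M$. Otherwise the curves $\gamma_j$ contain points that go to infinity, so $B_j\to0$ by (A1). In this case the upper limit of the first integral is at most
$$2\int_\R\chi\,dy\ \sup_{x\ge M-\ell}\big(|p|+|u|^2\big),$$
which tends to zero as $M\to\infty$. This proves \eqref{step2}.

\medskip{\bf Step 3.} \emph{Conclusion.}

\medskip
Apply Proposition \ref{mono} with $G=D_j$ and let $j\to\infty$. By Step 2, $\cD(N)\le2\int|\chi'||u|^2$. Take $\beta(y)=\beta_0(y/R)$ with $R\geq\ell$, where $\beta_0$ is supported in $[-2,2]$ and equals $1$ in $[-1,1]$. If $e\in\mathbb S^1$ is the vertical direction, we obtain
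\begin{equation}\label{strip}
\cD(N)\le C\,E_R(e),\qquad E_R(e):=\frac1R\int_{\{|z\cdot e|<2R\}}|u|^2 .
\end{equation}

The field $u$ is bounded, and by (A2) it belongs to weak $L^2$. Hence $u\in L^3$, and H\"older's inequality gives $|u|^2/(1+|z|)\in L^1$. By Fubini's theorem and dominated convergence,
$$\int_{\mathbb S^1}E_R(e)\,de\le C\int_{\R^2}|u|^2\min\Big\{\frac1R,\frac1{|z|}\Big\}\,dz\to0\quad\text{as }R\to\infty .$$
Thus $\liminf_{R\to\infty}E_R(e)=0$ for almost every $e$. By \eqref{strip}, $\cD(N)=0$ for almost every rotation of the axes, and Lemma \ref{end} gives (ii).
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{C}}

In this section $\chi\equiv1$. The hypotheses of both theorems are invariant under rotations about the origin. By Lemma \ref{end}, it is enough to show that $\Omega$ contains a closed streamline and that $\cD(N)=0$ for every collar $N\subset\Omega$.

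\subsection{Proof of Theorem \ref{B}}
The field $v=u1_\Omega$ belongs to $W^{1,q}(\cO)\subset C(\overline\cO)$ and is tangent to $\partial\cO$.

\medskip{\bf Step 1.} \emph{Reduction.}

\medskip
If $u$ does not vanish on $\Gamma_i$, a one-sided neighborhood of $\Gamma_i$ is either contained in $\Omega$ or disjoint from it. So for each $i\ge1$ either $v=0$ on $\Gamma_i$, or $v=u\ne0$ near $\Gamma_i$. The same holds for $\Gamma_0$ if $|u|$ is constant there.

We extend $v$ by zero to the holes on whose boundary it vanishes. If $v=0$ on $\Gamma_0$, we also extend it by zero to a large disk centered at the origin. Keeping the notation, we now have a clockwise field $v$ in $\cO$, with $\{v\ne0\}=\Omega$, such that:
\begin{itemize}
\item each $\Gamma_i$, $i\ge1$, is a closed streamline that has constant speed or is a circle centered at the origin;
\item $\Gamma_0$ is a closed streamline with constant speed, or it is a circle centered at the origin.
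\end{itemize}

On a closed streamline with constant speed, $Q=0$ by \eqref{slice}. On a circle centered at the origin, $m=0$ and again $Q=0$. The stream function $\phi$ of $v$ is single valued and of class $C^1$ up to the boundary. Hence the continuity of $Q$ also holds up to a boundary streamline.

Given $\e>0$, we can therefore choose closed streamlines $\gamma_i\subset\Omega$, $i\ge1$, arbitrarily close to $\Gamma_i$, with $|Q(\gamma_i)|\le\e$. If $\Gamma_0$ is a closed streamline with constant speed, we choose $\gamma_0$ in the same way. Then Proposition \ref{mono} gives $\cD(N)\le(n+1)\e$ for any given collar $N$, and we are done.

\medskip{\bf Step 2.} \emph{The case in which $\Gamma_0$ is a circle.}

\medskip
Normalize $\phi=0$ on $\Gamma_0$, and extend $\phi$ by constants to $\R^2$. By Lemma \ref{holes}, $\phi\ge0$. Consequently $\phi>0$ in $\Omega$. Also $\phi>0$ on $\Gamma_i$ for $i\ge1$, because $\phi$ increases towards the hole. Regular positive levels of $\phi$ provide closed streamlines in $\Omega$.

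Fix a collar $N$, and take the curves $\gamma_i$ so close to $\Gamma_i$ that $N$ lies outside them. Since $\Omega$ is connected, for every small regular value $c>0$ there is a component of $\{\phi>c\}$ that contains $N$ and all the $\gamma_i$. By Lemma \ref{holes} it is the interior of a closed streamline $\gamma^c$. Proposition \ref{mono} yields
$$\cD(N)\le Q(\gamma^c)+n\e .$$

By Stokes' theorem, $\int_{\gamma^c}|v|\,ds\le\|\omega\|_{L^1(\Omega)}+\sum_{i\ge1}\int_{\Gamma_i}|v|\,ds$, which is independent of $c$. Thus
$$Q(\gamma^c)=\frac12\int_{\gamma^c}\psi(m)\,\phi_x\,|v|\,ds\le C\,\sup_{\gamma^c}\big(\psi(m)\phi_x\big)^+ .$$
We claim that this supremum tends to zero as $c\to0$. Otherwise there are points $z_j\in\gamma^{c_j}$, with $c_j\to0$ and $z_j\to\bar z$, such that
\begin{equation}\label{contra}
\psi(m(z_j))\,\phi_x(z_j)\ge\delta>0 .
\end{equation}
Then $\phi(\bar z)=0$ and $\phi_x(\bar z)\neq0$. Since $\phi\ge0$, it follows that $\bar z\in\Gamma_0$ and that $\nabla\phi(\bar z)$ points towards the origin.

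Assume that $\phi_x(\bar z)>0$; the other case is symmetric. Then $\bar z$ is the left end of a horizontal chord of $\Gamma_0$. The points $z_j^*$ lie inside $\Gamma_0$, so $\limsup m(z_j)\le0$, which contradicts \eqref{contra}.

Letting $c\to0$ and then $\e\to0$, we get $\cD(N)=0$. \qed

\subsection{Proof of Theorem \ref{C}}
If $\alpha=0$, the result follows from Theorem \ref{A} and Remark \ref{yud}. If $\Omega$ is bounded, it follows from Proposition \ref{compact}. So let $\alpha\ne0$ and let $\Omega$ be unbounded.

The field $U=K*\omega_0$ tends to zero at infinity. Hence $\Omega$ contains the exterior of a disk. Changing the signs of $\omega_0$ and $\alpha$ if necessary, we assume that $\alpha>0$.

\medskip{\bf Step 1.} \emph{Choice of a large streamline.}

\medskip
The stream function $\phi$ of $u$ satisfies
\begin{equation}\label{asym}
|\nabla\phi+\alpha z|=|U|\to0,\qquad\phi=-\tfrac\alpha2|z|^2+o(|z|)\qquad\text{as }|z|\to\infty .
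\end{equation}
Let $R$ be large and let $-\frac\alpha2(\frac53R)^2<c<-\frac\alpha2(\frac43R)^2$. By \eqref{asym}, the set $\{\phi=c\}$ is a radial graph in $A_R$, of length at most $CR$, on which $|u|$ is comparable to $R$. It is a clockwise closed streamline. By (i), $u1_\Omega$ is a clockwise field.

By the coarea formula, for any $F\ge0$ the mean over these values of $c$ of $\int_{\{\phi=c\}}F\,ds$ is at most $\frac CR\int_{A_R}F$. In view of Lemma \ref{far}, we can choose one of these curves, $\gamma=\gamma_R$, such that
\begin{equation}\label{good}
\int_\gamma|U|\,ds\le C,\qquad\int_\gamma|U\cdot e_r|\,ds+\max_\gamma|U|\le\e_R,
\end{equation}
where $\e_R\to0$ as $R\to\infty$. For large $R$, Proposition \ref{mono} gives $\cD(N)\le Q(\gamma_R)$. It remains to prove that $Q(\gamma_R)\to0$.

\medskip{\bf Step 2.} \emph{Estimate of $Q(\gamma_R)$.}

\medskip
Along $\gamma$ we have $\frac d{ds}|z|^2=2\,z\cdot U/|u|$. By \eqref{good}, the oscillation of $|z|^2$ on $\gamma$ is at most $C\e_R$. Since $|u|^2=\alpha^2|z|^2-2\alpha z^\perp\cdot U+|U|^2$, there is a constant $k$ such that
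$$\big||u|^2-k\big|\le C\e_R+CR\,|U|\quad\text{on }\gamma .$$
By \eqref{slice}, $\int_\gamma\psi(m)\nu_1\,ds=0$. Using that $|\nu_1|=|\phi_x|/|u|$, together with \eqref{good}, we obtain
$$|Q(\gamma)|\le\sup_\gamma|\psi(m)\phi_x|\int_\gamma\frac{\big||u|^2-k\big|}{|u|}\,ds\le C\sup_\gamma|\psi(m)\phi_x| .$$

Consider a horizontal chord $[a,b]\times\{y\}$ of $\gamma$. We know that $|b^2-a^2|\le C\e_R$, and that $|\phi_x+\alpha x|\le\e_R$ at both ends.

If $a<0<b$, then at both ends $|m||x|\le|m|(b-a)\le C\e_R$. Since $|\psi(m)|\le\min\{1,C|m|\}$, we get $|\psi(m)\phi_x|\le C\e_R$.

If $a\ge0$, then $\phi_x(a,y)>0$ forces $a\le C\e_R$, and so $b\le C\sqrt{\e_R}$. Hence $|\phi_x|\le C\sqrt{\e_R}$ at both ends. The case $b\le0$ is symmetric.

Therefore $|Q(\gamma_R)|\le C\sqrt{\e_R}\to0$. \qed

\section{Further comments and remarks}

\begin{proof}[Proof of Corollary \ref{D}]
(1) No closed streamline can have its interior contained in $\Omega$, for $\phi$ would have a critical point there. So every closed streamline in $\Omega$ encloses the only bounded component of $\R^2\setminus\Omega$. Any two of them are then nested, and the region between them lies in $\Omega$. If their orientations were opposite, $\phi$ would have an extremum in that region. Thus (i) holds.

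(2) Assume that $\omega\ge0$. The counterclockwise circulation along a closed streamline is nonzero and equals the integral of $\omega$ over its interior. Hence all closed streamlines are counterclockwise, and (ii) holds for every component. In such a component,
$$2\pi r^2V(r)=\int_{\{|z-z_0|<r\}}\omega$$
is positive and nondecreasing, which forces $R_2=+\infty$. So there is at most one component, and $u$ vanishes in its complement.

(3) Here the set $\{u\ne0\}$ is connected and dense. If $\phi$ is not radial, this set contains closed streamlines of both orientations. A clockwise one encloses a local maximum of $\phi$, and a counterclockwise one encloses a local minimum.
\end{proof}

Some condition at infinity is needed in Theorem \ref{A}. The stream function $x^2+2y^2$ has elliptic streamlines, all with the same orientation. The Kelvin--Stuart flow, given by $\phi=\log(\sqrt2\cosh y+\cos x)$, has bounded velocity, and all its eddies turn in the same direction. We have not been able to remove (A1) for finite energy flows with unbounded vorticity. For this reason Theorem \ref{A} does not formally contain the result of \cite{der}, where the decay of $u$ and $p$ is part of the conclusion.

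\medskip

A single eddy of the opposite orientation is enough to break the symmetry. Let $J_n$ be the Bessel functions, and let $k_n$ be the first positive zero of $J_n$. In the unit disk, the Lamb--Chaplygin dipole $\phi=J_1(k_1r)\cos\theta$ has exactly two interior stagnation points, a maximum and a minimum. So assertions (1) and (3) of Corollary \ref{D} cannot be improved in the setting of Theorem \ref{B}.

The dipole also has two stagnation points on the boundary. If these are excluded, and the interior ones are nondegenerate, then Corollary \ref{D} and the Poincar\'e--Hopf theorem show that a noncircular flow in the disk has at least three stagnation points. Five do occur, for instance for
$$\phi=J_0(k_2r)+\e J_2(k_2r)\cos2\theta$$
with $\e\ne0$ small. Indeed, the maximum at the origin persists, while the circle of minima $r=k_1/k_2$ breaks into two minima and two saddles. We do not know whether three stagnation points can occur, either in this setting or inside the support of a compactly supported flow.

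\end{document}
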